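\documentclass[11pt,letterpaper]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}

\title{On the first $\ell^p$-cohomology of hyperbolic Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the first $\ell^p$-cohomology of every hyperbolic Poincar\'e duality group of dimension $n$ vanishes for $1<p\le n-1$. This range is optimal in every dimension. The result applies to all closed aspherical manifolds with hyperbolic fundamental group, with no assumption on curvature.
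\end{abstract}

\section{Introduction}

Let $G$ be an infinite finitely generated group and let $1<p<\infty$. Denote by $D_p(G)$ the space of functions $f\colon G\to\R$ such that the sum of $|f(x)-f(y)|^p$ over the edges $xy$ of a Cayley graph is finite. The \emph{first $\ell^p$-cohomology} of $G$ is
$$
\ell^pH^1(G)=D_p(G)/(\ell^p(G)+\R)\cong H^1(G,\ell^p(G)).
$$
It is a quasi-isometry invariant, whose study goes back to Pansu \cite{Pan89} and Gromov \cite[\S 8]{Gro}. For a non-elementary hyperbolic group it is non-zero when $p$ is large, and a basic problem is to estimate the critical exponent
$$
p(G)=\inf\{p>1\mid \ell^pH^1(G)\ne 0\}.
$$
The model case is the fundamental group of a closed real hyperbolic $n$-manifold, for which $\ell^pH^1(G)\neq 0$ exactly when $p>n-1$ \cite{Pan89}.

Bourdon and Pajot \cite{BP} bounded $p(G)$ from above by the Ahlfors regular conformal dimension of the boundary $\partial G$. Lower bounds are harder to obtain. Bourdon and Kleiner \cite{BK} showed that the two numbers agree if $\partial G$ has the combinatorial Loewner property, but in general they differ. For closed $n$-manifolds with sectional curvature in $[-1,-\kappa^2]$, Pansu \cite{Pan08} proved vanishing for $p<1+(n-2)\kappa$ (see also \cite{St}). This bound reaches $n-1$ only in constant curvature, and tends to $1$ as the pinching gets worse.

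For $p=2$, vanishing is predicted for all closed aspherical manifolds of dimension at least $3$ by the Singer conjecture \cite[Chapter 11]{L}. A proof of that conjecture in dimension $4$ appears in the recent preprint \cite{O}. The corresponding question for general $p$ is whether the first $\ell^p$-cohomology of an aspherical $n$-manifold vanishes in the whole range where it does in the model case. We answer it for hyperbolic groups.

\begin{thm}\label{main}
Let $G$ be a hyperbolic Poincar\'e duality group of dimension $n\ge 3$. Then $\ell^pH^1(G)=0$ for all $1<p\le n-1$.
\end{thm}

Thus real hyperbolic lattices minimize $p(G)$ among these groups. In terms of manifolds, we get the following.

\begin{cor}\label{cor1}
Let $M$ be a closed aspherical Riemannian $n$-manifold with hyperbolic fundamental group, and let $1<p\le n-1$. Then every function on the universal cover $\widetilde M$ with gradient in $L^p$ is the sum of a constant and an $L^p$-function. In particular, every $p$-harmonic function of finite $p$-energy on $\widetilde M$ is constant.
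\end{cor}

The existence of a compact quotient is essential. In every dimension there are homogeneous simply connected manifolds of negative curvature whose critical exponent is arbitrarily close to $1$ \cite{Pan89}. Nor can $n-1$ be replaced by $\dim\partial G$ for an arbitrary hyperbolic group, since a free product of two infinite groups has $p(G)=1$. What holds in general is the next theorem. Throughout the paper, a \emph{continuum} is a compact connected metric space with more than one point.

\begin{thm}\label{gen}
Let $G$ be a non-elementary hyperbolic group, let $k\ge 2$ be an integer, and let $1<p\le k$. Let $L\subseteq\partial G$ be a continuum which is not separated by any closed subset of topological dimension at most $k-2$. Then every $f\in D_p(G)$ converges to one and the same limit along all geodesic rays ending in $L$.
\end{thm}

\begin{cor}\label{cor2}
Suppose that the boundary of a hyperbolic group $G$ is a continuum which is not separated by any closed subset of dimension at most $k-2$, where $k\ge2$ (for example, $\partial G\cong S^k$). Then $\ell^pH^1(G)=0$ for all $1<p\le k$.
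\end{cor}

The proof starts with a count of level sets, as in Szpilrajn's comparison of topological and Hausdorff dimensions \cite[Chapter VII]{HW}: generic level sets of $k$ translates of $f$ do not meet in $\partial G$. To deduce a bound on dimension, one has to control the continua on which \emph{all} translates of $f$ are constant. These are close relatives of the equivalence classes studied in \cite{BK}, and in the homogeneous examples above they foliate the boundary minus a point. Our main step is to show that for a discrete group, $f$ takes only countably many values on such continua. This rests on a finiteness result for isometric actions, Proposition \ref{fin}, which we prove by an entropy argument. It may be compared with Gaboriau's work on systems of isometries of intervals with independent generators \cite{Gab}, although no invariant measure is available in our setting.

\section{Preliminaries}

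Let $G$ be a non-elementary hyperbolic group with a fixed Cayley graph. We write $\dist$ for the word metric, $|x|=\dist(1,x)$, and $(x|y)_z$ for the Gromov product, omitting $z$ if $z=1$. Fix $\delta\ge 1$ such that
$$
(x|y)_z\ge\min\{(x|u)_z,(u|y)_z\}-\delta
$$
for all $x,y,z,u\in G$. A \emph{ray} is a geodesic ray starting at $1$. The letter $C$ denotes positive constants, which may change from line to line. Unless stated otherwise, they depend only on $G$ and $p$.

We use standard facts about hyperbolic groups from \cite{BH,CDP}. There are $q\in(0,1)$ and a metric $d$ on the compactification $\overline G=G\cup\partial G$ such that
$$
C^{-1}q^{(x|y)}\le d(x,y)\le Cq^{(x|y)}
$$
for all distinct $x,y\in\overline G$. Diameters and Hausdorff dimensions of subsets of $\overline G$ refer to $d$. If a vertex $y$ lies on a geodesic from $1$ to $z\in\overline G$, then $d(y,z)\le Cq^{|y|}$. Every vertex is within a bounded distance of a ray. The boundary has finite topological dimension, and every proper closed subset of it has translates of arbitrarily small diameter.

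Choose $R_0\ge 1$ such that the Rips complex of $G$ with parameter $R_0$ is simply connected. Then fix $R\ge R_0$ so large that the following holds.
\begin{enumerate}
\item[($\ast$)] If a vertex $x$ lies on a ray to $\xi$, and $z\in\overline G$ satisfies $d(\xi,z)\le q^{|x|}$, then every geodesic from $1$ to $z$ has a vertex within distance $R/2$ of $x$.
\end{enumerate}

We need two results from topology. The empty set has dimension $-1$.

\begin{thm}[Hurewicz--Menger, Tumarkin; {\cite[Theorem VI 8]{HW}}]\label{HW}
Every compact metric space of finite dimension $m\ge1$ contains a continuum which is not separated by any closed subset of dimension at most $m-2$.
\end{thm}

\begin{thm}[Bestvina--Mess \cite{BM}]\label{BM}
For a hyperbolic group $G$ and $n\ge 2$, the \v Cech cohomology group $\check H^{n-1}(\partial G;\Z)$ is isomorphic to $H^n(G,\Z G)$.
\end{thm}

Finally, we use conditional entropy $H(\,\cdot\mid\cdot\,)$ and mutual information $I(\,\cdot\,;\cdot\,)$, with natural logarithms. Below, $w$ takes finitely many values, while $a$ and $b$ take values in standard Borel spaces. For the following facts see, e.g., \cite{Gray}.
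\begin{enumerate}
\item[(E1)] If $a$ and $b$ are conditionally independent given $w$, then $I(w;b\mid a)\le I(w;b)$.
\item[(E2)] Let $(g_i)_{i\in\Z}$ be a stationary finite-valued process of entropy $h$, and let $w=(g_1,\ldots,g_n)$. Then $H(w)=nh+o(n)$ and
$$H(w\mid g_0,g_{-1},\ldots)=H(w\mid g_{n+1},g_{n+2},\ldots)=nh.$$
\item[(E3)] (Donsker--Varadhan.) For every bounded Borel function $\varphi(a,b,w)$,
$$\EE\varphi\le I(w;b\mid a)+\log\EE_0e^{\varphi}.$$
Here $\EE_0$ refers to the law under which $(a,w)$ and $(a,b)$ keep their distributions, but $w$ and $b$ are conditionally independent given $a$.
\end{enumerate}

\section{Proofs}

We begin with the finiteness result. It does not involve $\ell^p$-cohomology.

\begin{prop}\label{fin}
Let $G$ act by isometries on a metric space $Z$, and let $K\subseteq Z$ be compact. For $a\in K$, put $T(a)=\{x\in G\mid x^{-1}a\in K\}$. Assume the following.
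\begin{enumerate}
\item[(a)] $T(a)\cap T(b)$ is finite for all distinct $a,b\in K$.
\item[(b)] There is an integer $r>100\delta$ such that every $T(a)$ contains five elements of length $r$ with pairwise Gromov products at most $r/10$.
\end{enumerate}
Then $K$ is finite.
\end{prop}

\begin{proof}
In this proof, constants may depend on $r$. Let $S=\{g\in G\mid |g|=r\}$. We say that $g,g'\in S$ \emph{diverge} if $(g|g')\le r/10$. For any $z\in G$, a set of pairwise divergent elements contains at most one $g$ with $(g|z)>r/5$.

A sequence $g_1,g_2,\ldots$ in $S$ is \emph{aligned} if $(g_i^{-1}|g_{i+1})\le r/5$ for all $i$. We write $x_0=1$ and $x_i=g_1\cdots g_i$. The $i$th step \emph{points to} $c\in G$ if $(x_i|c)_{x_{i-1}}>r/3$. If it does not, then it increases the distance from $c$ by at least $r/3$, and $(x_{i-1}|c)_{x_i}\ge 2r/3$. For an aligned sequence, the last inequality gives $(x_{i+1}|c)_{x_i}\le r/5+\delta\le r/3$. So \emph{the steps pointing to $c$ form an initial segment}. In particular, the $x_i$ are pairwise distinct, and each of the first $n$ steps points to $x_n$.

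Suppose that exactly $J$ of the first $n$ steps point to $c$. We claim that
\begin{equation}\label{turn}
(c|x_n)_{x_J}\le r/3+\delta .
\end{equation}
This is clear if $J=n$. Otherwise, no step of the reversed path $x_n,\ldots,x_0$ points to $x_n$, so $(x_{J+1}|x_n)_{x_J}\ge2r/3$. Since $(x_{J+1}|c)_{x_J}\le r/3$, we obtain (\ref{turn}).

By a \emph{branching walk} we mean a random point $a_0\in K$ together with a random aligned sequence $g_1,g_2,\ldots$ such that all the points $a_i=x_i^{-1}a_0$ lie in $K$, and
$$
\PP\big((g_{i+1}|z)>r/3\;\big|\; a_0,g_1,\ldots,g_i\big)\le 1/2
$$
for all $i\ge 0$ and $z\in G$. For a branching walk and any fixed $c\in G$, we have
\begin{equation}\label{geom}
\PP(\text{the first $j$ steps point to $c$}\mid a_0)\le 2^{-j}.
\end{equation}
In particular, $\PP(x_n=c\mid a_0)\le 2^{-n}$, and therefore
\begin{equation}\label{forw}
H(x_n\mid a_0)\ge n\log 2.
\end{equation}

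Say that $a\in K$ \emph{branches into} a set $B\subseteq K$ if there are three pairwise divergent $g\in S$ with $g^{-1}a\in B$. Whatever the previous step was, at least two of these elements keep the sequence aligned. Choosing between two such elements by a fair coin satisfies the inequality in the definition of a branching walk.

Assume that $K$ is infinite.

\medskip
\noindent\emph{Step 1. There is a sequence of branching walks, indexed by $k\to\infty$, such that:
\begin{enumerate}
\item[(W1)] $\PP(a_0=a)\to0$ for every $a\in K$;
\item[(W2)] the laws of $(g_1,g_2,\ldots)$ converge weakly to a shift-invariant measure;
\item[(W3)] $\liminf_{k\to\infty}H(x_n\mid a_n)\ge n\log2-\log|S|$ for every $n$.
\end{enumerate}}

For a finite set $A\subseteq K$, let $\widehat A$ be the smallest subset of $K$ that contains $A$ and contains every point that branches into it. There are two cases.

\medskip
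\noindent\emph{Case 1: $\widehat A$ is infinite for some finite $A$.}
Adding points to $A$ one at a time, we find for each $k$ a finite set $W\supseteq A$ with $|W|\ge k^3|S|^{2k}$ such that every point of $W\setminus A$ branches into $W$. Choose $a_0$ uniformly in $W$ and run a branching walk by coin tosses. From points of $W\setminus A$ we step into $W$, and from other points we step into $K$, as (b) allows.

For $t\le 2k$ and $a\in K$ we have
\begin{equation}\label{atom}
\PP(a_t=a)\le|S|^t/|W|\le k^{-3}.
\end{equation}
Hence the walk stays in $W$ up to time $2k$, except on an event of probability at most $2|A|k^{-2}$. The variable $a_t$ takes at most $|W||S|^t$ values, and $(a_t,x_t)$ determines $a_0$. So for large $k$ and all $t\le2k$,
$$
\log|W|-t\log|S|\le H(a_t)\le\log|W|+1.
$$
Let $n\le k$ and $y_t=g_{t+1}\cdots g_{t+n}$. The pairs $(a_t,y_t)$ and $(a_{t+n},y_t)$ determine each other. Applying (\ref{forw}) to the walk started at time $t$, we get
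$$
H(y_t\mid a_{t+n})\ge n\log2+H(a_t)-H(a_{t+n}).
$$
The sum over $t$ telescopes, which gives
\begin{equation}\label{tel}
\frac1k\sum_{t=0}^{k-1}H(y_t\mid a_{t+n})\ge n\log2-\frac{n(n\log|S|+1)}{k}.
\end{equation}
Now start the walk at an independent time chosen uniformly in $\{0,\ldots,k-1\}$. The result is again a branching walk. Condition (W1) follows from (\ref{atom}). Condition (W3) follows from (\ref{tel}), because conditioning on the starting time can only decrease entropy. Condition (W2) holds along a subsequence.

\medskip
\noindent\emph{Case 2: $\widehat A$ is finite for every finite $A$.}
Fix $A$. For small $\e>0$, let $U$ be the open $\e$-neighborhood of $\widehat A$ in $K$. We claim that every $a\in K$ that branches into $U$ lies in $U$. Indeed, since the action is isometric, $a$ is within $\e$ of three points $s_iu_i$, where $u_i\in\widehat A$ and $s_1,s_2,s_3\in S$ diverge pairwise. The set $S\widehat A$ is finite and $K$ is closed. So if $\e$ is small enough, these three points coincide and lie in $K$. This common point branches into $\widehat A$, hence belongs to $\widehat A$, and the claim follows.

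As $K$ is infinite, we may assume that the compact set $B=K\setminus U$ is non-empty. For $a\in B$, at most two of the five elements in (b) lead into $U$. Thus every point of $B$ branches into $B$.

Consider the compact space of quadruples $(a,g,s,s')\in B\times S^3$ such that $s$ and $s'$ diverge, the pairs $g,s$ and $g,s'$ are aligned, and $s^{-1}a,(s')^{-1}a\in B$. Run a branching walk in $B$ from any point. At each time, record the current point, the previous step, and the two options for the next step. Let $\lambda$ be a weak limit point of the Ces\`aro averages of the laws of these quadruples. Under $\lambda$, the law of $(a,g)$ is the average of the laws of $(s^{-1}a,s)$ and $((s')^{-1}a,s')$. We therefore obtain a stationary Markov chain $(a_i,g_i)_{i\in\Z}$ on $B\times S$: given $(a,g)$, draw $(s,s')$ from the conditional law under $\lambda$ and toss a coin. Its forward half is a branching walk with $a_0\notin A$.

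By (a), the point $a_0$ is determined by $g_0,g_{-1},\ldots$, since these steps specify infinitely many elements of $T(a_0)$. Similarly, $a_n$ is determined by $g_{n+1},g_{n+2},\ldots$. Both dependences are continuous, by compactness of $K$. It follows from the Markov property that the process $(g_i)$ has entropy $h=H(g_1\mid a_0,g_0)$. For $w=(g_1,\ldots,g_n)$, the Markov property and (E2) give
$$
H(w\mid a_0)\le nh+\log|S|,\qquad H(w\mid a_n)\ge nh.
$$
The pairs $(a_0,x_n)$ and $(a_n,x_n)$ determine each other, so
$$
H(x_n\mid a_n)-H(x_n\mid a_0)=H(w\mid a_n)-H(w\mid a_0)\ge-\log|S|.
$$
With (\ref{forw}), this is the inequality required in (W3).

Now choose such walks inductively. Having chosen the first $k-1$, enumerate the atoms of each of their initial distributions, and let $A$ consist of the first $k$ atoms of each. This ensures (W1), and (W2) holds along a subsequence.

\medskip
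\noindent\emph{Step 2. Conditions (W1)--(W3) are contradictory.}

\medskip
The idea is to accompany the walk by a second point, which reveals little about the steps taken. By (a), the two points together single out a place in $G$, and the walk has to move away from this place. This allows us to retrace the walk.

Let $\nu$ be the limit measure in (W2), extended to a shift-invariant measure on $S^{\Z}$. Every finite word of positive $\nu$-probability occurs in one of our walks. By compactness, for $\nu$-almost every sequence there are points $\beta_i\in K$, $i\in\Z$, with $\beta_i=g_i^{-1}\beta_{i-1}$. As above, $\beta_0$ is determined by $g_0,g_{-1},\ldots$, and $\beta_n$ by $g_{n+1},g_{n+2},\ldots$. Fix $n$ and put $w=(g_1,\ldots,g_n)$. By (E2),
$$
I_\nu(w;\beta_0)\le\kappa_n\quad\text{and}\quad I_\nu(w;\beta_n)\le\kappa_n,\qquad\text{where }\kappa_n=o(n).
$$

Consider the $k$th walk. Given its first $n$ steps $w$, draw $b_0$ from the $\nu$-conditional law of $\beta_0$ given $w$, independently of everything else. If $\nu(w)=0$, let $b_0$ be a fixed point of $K\cap x_nK$, depending only on $w$. Put $b_n=x_n^{-1}b_0\in K$. The conditional laws of $b_0$ and $b_n$ given $w$ do not depend on $k$, and the law of $w$ converges. Hence
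\begin{equation}\label{info}
\lim_{k\to\infty}I(w;b_0)\le\kappa_n,\qquad\lim_{k\to\infty}I(w;b_n)\le\kappa_n.
\end{equation}
There are finitely many of these conditional laws, so (W1) and dominated convergence show that $\PP(a_0=b_0)\to0$.

For distinct $a,b\in K$, the set $T(a)\cap T(b)$ is finite and contains $1$. Let $c(a,b)$ be the first vertex, in a fixed enumeration of $G$, that minimizes the maximal distance to the points of this set. Put $c(a,a)=1$. The function $c$ is Borel. By hyperbolicity, any two minimizers are at distance at most $C$ \cite[Lemma III.$\Gamma$.3.3]{BH}. Since $T(a_n)=x_n^{-1}T(a_0)$, and likewise for $b_n$, we have
\begin{equation}\label{cent}
\dist\big(c(a_n,b_n),\,x_n^{-1}c(a_0,b_0)\big)\le C\qquad\text{if }a_0\ne b_0.
\end{equation}

Let $J$ be the number of steps, among the first $n$, that point to $c(a_0,b_0)$. If $w$ and $b_0$ were conditionally independent given $a_0$, then (\ref{geom}) would bound the expectation of $2^{J/2}$ by $\sum_j2^{-j/2}<4$. So (E3) and (E1) yield
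\begin{equation}\label{EJ}
\EE J\le 3I(w;b_0)+4.
\end{equation}

By (\ref{turn}), the vertex $1$ is within $rJ+C$ of a geodesic from $x_n$ to $c(a_0,b_0)$. Suppose that $a_0\neq b_0$, or equivalently $a_n\ne b_n$. Translating by $x_n^{-1}$ and using (\ref{cent}), we see that $x_n^{-1}$ is within $rJ+C$ of any geodesic from $1$ to $c(a_n,b_n)$. Also, $|x_n|\le rn$. Thus, once $a_n$, $b_n$ and $J$ are known, there are at most $nC^{J+1}$ possibilities for $x_n$. Since $H(J)\le\log(n+1)$, it follows that
$$
H(x_n\mid a_n,b_n)\le C(1+\log n+\EE J)+\PP(a_0=b_0)\,n\log|S|.
$$
On the other hand, (E1) gives
$$
H(x_n\mid a_n)-H(x_n\mid a_n,b_n)\le I(w;b_n\mid a_n)\le I(w;b_n).
$$
Let $k\to\infty$. By (W3), (\ref{info}) and (\ref{EJ}),
$$
n\log2-\log|S|\le C(1+\log n+\kappa_n),
$$
where $C$ does not depend on $n$. This is false for large $n$.
\end{proof}

We now turn to functions. For $f\in D_p(G)$ and $g\in G$, the \emph{translate} $f_g$ is defined by $f_g(x)=f(gx)$. Put
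$$
\nabla f(x)=\max\{|f(x)-f(y)|\;:\;\dist(x,y)\le R\}.
$$
Then $\nabla f\in\ell^p(G)$ and $\|\nabla f_g\|_p=\|\nabla f\|_p$. For $\xi\in\partial G$, we write $f(\xi)$ for the limit of $f$ along a ray to $\xi$, provided it exists and is finite. As $\nabla f$ tends to zero at infinity, this does not depend on the ray or on its origin, and $f_g(\xi)=f(g\xi)$.

The limit $f(\xi)$ exists outside a set of Hausdorff dimension zero. Indeed, there are $O(n^{2p})$ vertices $y$ with $|y|=n$ and $\nabla f(y)>n^{-2}$. The rays through any one of them end in a set of diameter at most $Cq^n$, and $f$ converges along every ray that meets only finitely many such vertices.

We will compare $f$ with its boundary values by means of a maximal function. Let
$$
\Cone_j(x)=\{y\in G\;:\;\dist(x,y)=j\le|y|-|x|+R\}
$$
and
$$
\rho_f(x)=\sum_{j\ge0}q^{j/p}\Big(\sum_{y\in\Cone_j(x)}\nabla f(y)^p\Big)^{1/p}.
$$
Note that $\rho_f\ge\nabla f$. For given $y$ and $j$, there are at most $C$ vertices $x$ with $y\in\Cone_j(x)$, since they lie within a bounded distance of a geodesic $[1,y]$ and at distance $j$ from $y$. Minkowski's inequality therefore gives
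\begin{equation}\label{max}
\|\rho_f\|_p\le C\|\nabla f\|_p.
\end{equation}

The next lemma is an inequality of Hardy type, in the spirit of the trace estimates in \cite{BP}. A subset of $G$ is \emph{$R_0$-connected} if any two of its points are joined within it by a chain with steps of length at most $R_0$.

\begin{lem}\label{hardy}
There is a constant $C_0$ with the following property. Let $f\in D_p(G)$ and $t\in\R$, and let $Y$ be either
\begin{enumerate}
\item[(i)] a continuum in $\partial G$ on which $f=t$ outside a set of Hausdorff dimension zero, or
\item[(ii)] an $R_0$-connected subset of $G$ on which $|f-t|\le\nabla f$.
\end{enumerate}
Let $x$ be a vertex on a ray to a point $\xi\in\overline Y\cap\partial G$, with $3q^{|x|}\le\diam Y$. Then $|f(x)-t|\le C_0\rho_f(x)$.
\end{lem}

\begin{proof}
Let $m=|x|$. The set $Y$ has points arbitrarily close to $\xi$, and a point at distance more than $q^m$ from $\xi$. By connectedness, for every $s\in(0,q^m)$ there is $z\in Y$ with
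$$
d(\xi,z)\le s\le d(\xi,z)+Cq^{|z|},
$$
where $q^{|z|}=0$ in case (i). Let $\gamma_s$ be a geodesic from $1$ to such a point. We can choose $\gamma_s$ as a Borel function of $s$. In case (ii) there are only countably many candidates. In case (i), the rays ending in $Y$ form a compact metric space, and a continuous map from such a space has a Borel section over its image.

Choose $s$ uniformly at random. In case (i), $f$ almost surely tends to $t$ along $\gamma_s$, because the Lipschitz function $d(\xi,\cdot)$ takes the exceptional set to a null set. By ($\ast$), the geodesic $\gamma_s$ has a vertex within $R/2$ of $x$. This vertex and all later ones lie in $\bigcup_j\Cone_j(x)$. So in both cases, almost surely,
$$
|f(x)-t|\le\nabla f(x)+\sum_{j\ge0}\ \sum_{y\in\gamma_s\cap\Cone_j(x)}\nabla f(y).
$$
Let $\pi(y)=\PP(y\in\gamma_s)$. If $y\in\gamma_s$, then $|d(\xi,y)-s|\le Cq^{|y|}$. Hence $\pi(y)\le Cq^{|y|-m}\le Cq^j$ for $y\in\Cone_j(x)$. A geodesic from $1$ meets $\Cone_j(x)$ in at most $R+1$ vertices, so the sum of $\pi$ over $\Cone_j(x)$ is at most $R+1$. By H\"older's inequality,
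$$
\sum_{y\in\Cone_j(x)}\pi(y)\nabla f(y)\le Cq^{j/p}\Big(\sum_{y\in\Cone_j(x)}\nabla f(y)^p\Big)^{1/p}.
$$
Taking expectations in the bound for $|f(x)-t|$ completes the proof.
\end{proof}

Define
$$
E_f(t)=\{x\in G\;:\;|f(x)-t|\le C_0\rho_f(x)\}.
$$
Let $\Lambda_f(t)$ be the set of $\xi\in\partial G$ such that every ray to $\xi$ has all but finitely many of its vertices in $E_f(t)$. By (\ref{max}), we have $f(\xi)=t$ at every point of $\Lambda_f(t)$. Lemma \ref{hardy} shows that $\overline Y\cap\partial G\subseteq\Lambda_f(t)$. In particular, the exceptional set in case (i) can be taken to be empty.

The following argument uses the familiar fact that minimal cuts in a finitely presented group are coarsely connected (cf.\ \cite{BB}).

\begin{lem}\label{sep}
Suppose that $\xi,\eta\in\partial G$ and $f(\xi)<t<f(\eta)$. Then $\Lambda_f(t)$ contains a closed set, possibly empty, that separates $\xi$ from $\eta$ in $\partial G$.
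\end{lem}

\begin{proof}
Extend $f$ affinely to the Rips complex $X$ with parameter $R_0$. The closed set $f^{-1}(t)$ separates a tail of a ray to $\xi$ from a tail of a ray to $\eta$. Since $X$ is simply connected, and hence unicoherent, some component $\Sigma$ of $f^{-1}(t)$ separates these tails. Let $Y$ be the set of vertices of the closed simplices meeting $\Sigma$. It satisfies (ii) of Lemma \ref{hardy}, so the closed set $F=\overline Y\cap\partial G$ lies in $\Lambda_f(t)$. In particular, $\xi,\eta\notin F$.

Let $\zeta\in\partial G\setminus F$. A geodesic between two vertices sufficiently close to $\zeta$ stays close to $\zeta$. It therefore avoids $Y$, and hence $\Sigma$. So all vertices near $\zeta$ lie in one component of $X\setminus\Sigma$. This component is a locally constant function of $\zeta$, and it takes different values at $\xi$ and $\eta$.
\end{proof}

Fix $f\in D_p(G)$. We call a continuum $L\subseteq\partial G$ \emph{flat} if every translate of $f$ has boundary values at all points of $L$ and is constant on $L$. For flat $L$, define $u_L\colon G\to\R$ by letting $u_L(g)$ be the value of $f_g$ on $L$.

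\begin{lem}\label{count}
The set $Z=\{u_L\mid L\text{ is flat}\}$ is countable.
\end{lem}

\begin{proof}
Suppose that $h\in D_p(G)$ equals $t$ on a continuum of diameter at least $\e$. Applying Lemma \ref{hardy} at a vertex whose length depends only on $\e$, we obtain
\begin{equation}\label{base}
|h(1)-t|\le C(\e)\rho_h(1).
\end{equation}
With $h=f_g$, this and (\ref{max}) show that $u_L-f$ is bounded for every flat $L$. So $\|u-u'\|_\infty$ is a metric on $Z$. The group acts on $Z$ isometrically by $(xu)(g)=u(gx)$, and $xu_L=u_{xL}$. It suffices to show that
$$
K=\{u_L\mid L\text{ is flat and }\diam L\ge\e\}
$$
satisfies the assumptions of Proposition \ref{fin} for all sufficiently small $\e>0$.

We first prove that $K$ is compact. Let $L,L'$ be flat continua of diameter at least $\e$ at Hausdorff distance at most $q^m$, where $3q^m\le\e$. As $L$ is connected, at least $\e q^{-m}/C$ vertices $x$ of length $m$ lie on rays ending in $L$. By ($\ast$), each of them is within $R$ of a vertex $x'$ of length $m$ on a ray ending in $L'$. For $h=f_g$, Lemma \ref{hardy} gives
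$$
|u_L(g)-u_{L'}(g)|\le(C_0+1)\rho_h(x)+C_0\rho_h(x').
$$
Each $x'$ occurs at most $C$ times. Summing $p$th powers over $x$ and using (\ref{max}), we get
\begin{equation}\label{cont}
\|u_L-u_{L'}\|_\infty^p\le C\e^{-1}q^m\|\nabla f\|_p^p.
\end{equation}
Any sequence of flat continua of diameter at least $\e$ has a subsequence $L_i$ that converges in the Hausdorff metric to a continuum $L$ of diameter at least $\e$. By (\ref{cont}), the functions $u_{L_i}$ converge uniformly to some $u$. Every point of $L$ is the end of a limit of rays ending in the sets $L_i$. Along this limit ray, Lemma \ref{hardy} yields $|f_g(x)-u(g)|\le C_0\rho_{f_g}(x)$ whenever $3q^{|x|}\le\e$. Thus $L$ is flat and $u=u_L\in K$.

Next we check (a). Let $u\in K$, $x\in T(u)$ and $g\in G$. Then $x^{-1}u=u_L$ with $\diam L\ge\e$, and $f_{gx}$ equals $u(g)$ on $L$. By (\ref{base}),
$$
|f(gx)-u(g)|\le C(\e)\rho_{f_{gx}}(1).
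$$
The right-hand side tends to $0$ as $x\to\infty$, by dominated convergence in the definition of $\rho$. So if $T(u)\cap T(u')$ is infinite, then $u(g)=u'(g)$ for all $g$.

Finally, we check (b). A continuum $L$ of diameter at least $\e$ contains points $\xi_1,\ldots,\xi_5$ at mutual distances at least $\e/4$. Let $g_i$ be the vertex of length $r$ on a ray to $\xi_i$. The pairwise Gromov products of the $g_i$ are bounded in terms of $\e$, so they are at most $r/10$ if $r=r(\e)$ is large. For large $r$, each $g_i$ is also within $C$ of a geodesic from $\xi_i$ to $\xi_j$, $j\ne i$. Hence $\diam(g_i^{-1}L)\ge\e_0$ for some $\e_0>0$ independent of $\e$. If $L$ is flat and $\e\le\e_0$, it follows that $g_i\in T(u_L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Fix $f\in D_p(G)$. By Lemma \ref{count}, the values that translates of $f$ take on flat continua form a countable set $V\subseteq\R$. We prove the following statement by downward induction on $j=k,\ldots,1$.
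\begin{enumerate}
\item[($P_j$)] For any translates $h_1,\ldots,h_j$ of $f$ and almost every $(t_1,\ldots,t_j)\in\R^j$, every compact subset of $\Lambda_{h_1}(t_1)\cap\cdots\cap\Lambda_{h_j}(t_j)$ has dimension at most $k-j-1$.
\end{enumerate}

Since $p\le k$, the functions $\rho_{h_i}$ lie in $\ell^k(G)$. By H\"older's inequality,
$$
\int_{\R^k}\big|E_{h_1}(t_1)\cap\cdots\cap E_{h_k}(t_k)\big|\,dt_1\cdots dt_k=(2C_0)^k\sum_{x\in G}\rho_{h_1}(x)\cdots\rho_{h_k}(x)<\infty.
$$
So for almost every $(t_1,\ldots,t_k)$, the sets $E_{h_i}(t_i)$ have finite intersection, and the sets $\Lambda_{h_i}(t_i)$ have empty intersection. This proves ($P_k$).

Let $1\le j<k$ and assume ($P_{j+1}$). By Fubini's theorem, almost every $(t_1,\ldots,t_j)$ has the following two properties. First, $t_1\notin V$. Second, for every translate $h$ of $f$ and almost every $t$, the conclusion of ($P_{j+1}$) holds for $h_1,\ldots,h_j,h$ and $t_1,\ldots,t_j,t$. Suppose that for such a tuple, the set $\bigcap_{i\le j}\Lambda_{h_i}(t_i)$ has a compact subset of dimension at least $k-j$. By Theorem \ref{HW}, it contains a continuum $N$ that is not separated by closed subsets of dimension at most $k-j-2$.

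Assume that $h(\xi)<h(\eta)$ for some translate $h$ and some $\xi,\eta\in N$. For almost every $t$ between these values, Lemma \ref{sep} and ($P_{j+1}$) provide a closed subset of $N$ of dimension at most $k-j-2$ that separates $\xi$ from $\eta$. This is impossible. Thus every translate of $f$ is constant on $N$ outside a set of Hausdorff dimension zero, and $N$ is flat by Lemma \ref{hardy}. But $h_1=t_1$ on $N$, contradicting $t_1\notin V$. This proves ($P_j$).

Now let $L$ be as in the theorem. The argument of the preceding paragraph, with ($P_1$) in place of ($P_{j+1}$), shows that $L$ is flat.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Let $f\in D_p(G)$. By Theorem \ref{gen}, $f$ takes a constant value $t$ on $\partial G$. Lemma \ref{hardy} gives $|f(x)-t|\le C_0\rho_f(x)$ for all but finitely many vertices $x$ that lie on rays. Every vertex is within a bounded distance of a ray, so $f-t\in\ell^p(G)$ by (\ref{max}).
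\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{BM}, the group $\check H^{n-1}(\partial G;\Z)$ is infinite cyclic. A generator $\omega$ is represented on a finite open cover, so it restricts to zero on closed sets of sufficiently small diameter. Since $G$ preserves $\omega$ up to sign, $\omega$ restricts to zero on every proper closed subset.

Suppose that a closed set $F$ of dimension at most $n-3$, possibly empty, separates $\partial G$. Then $\partial G=A\cup B$, where $A$ and $B$ are proper closed subsets and $A\cap B=F$. As $\check H^{n-2}(F;\Z)=0$, the Mayer--Vietoris sequence shows that $\omega$ restricts non-trivially to $A$ or to $B$, a contradiction. Hence Corollary \ref{cor2} applies with $k=n-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The group $G=\pi_1(M)$ is a Poincar\'e duality group of dimension $n$, and the first $L^p$-cohomology of $\widetilde M$ is isomorphic to $\ell^pH^1(G)$ \cite{Gro,Pan89}. So the first assertion follows from Theorem \ref{main}. Let $u$ be $p$-harmonic with finite $p$-energy. Then $u-t\in W^{1,p}(\widetilde M)$ for some constant $t$. Since $\widetilde M$ is complete, compactly supported functions are dense in this Sobolev space. We may therefore test the equation for $u$ against $u-t$, which gives $\int|\nabla u|^p=0$.
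\end{proof}

Hyperbolicity is used throughout the proof, and we do not know whether it is needed for the conclusion.

\begin{prob}
Let $M$ be an arbitrary closed aspherical $n$-manifold. Does the reduced first $\ell^p$-cohomology of $\pi_1(M)$ vanish for $1<p\le n-1$?
\end{prob}

Our argument also gives no information about the case of equality.

\begin{prob}
Let $G$ be a hyperbolic Poincar\'e duality group of dimension $n\ge4$ with $p(G)=n-1$. Is $G$ isomorphic to a cocompact lattice in the isometry group of real hyperbolic $n$-space?
\end{prob}

\end{document}
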